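\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\lab}[1]{\widehat d[#1]}
\newcommand{\capof}{\operatorname{cap}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\LE}{\mathcal{L}}
\newcommand{\SE}{\mathcal{S}}

\title{Breaking the Sorting Barrier Beyond Sparse Directed Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that solves single-source shortest paths (SSSP) on directed graphs with arbitrary non-negative real weights in $O((m+n\log^{2/3}n)\log\log n)$ expected time in the comparison-addition model. The recent $O(m\log^{2/3}n)$ and roughly $O(m\sqrt{\log n})$ bounds charge a power of $\log n$ to every edge, and give no improvement over Dijkstra's algorithm once $m\ge n\sqrt{\log n}$. Our bound charges it only to the vertices. It is within a factor $O(\log\log n)$ of linear for all $m\ge n\log^{2/3}n$.
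\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a directed graph with $n$ vertices, $m$ edges and weights $w:E\to\mathbb R_{\ge0}$. The single-source shortest path problem (SSSP) asks for the distance from a source $s$ to each vertex. We study it in the \emph{comparison-addition} model, where weights can only be added and compared.

For almost forty years the best bound was $O(m+n\log n)$, from Dijkstra's algorithm \cite{Dij59} with Fibonacci heaps \cite{FT87}. Duan, Mao, Mao, Shu and Yin \cite{DMMSY25} beat it on sparse graphs with a deterministic $O(m\log^{2/3}n)$-time algorithm. Duan, Mao, Shu and Yin \cite{DMSY26} improved this to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$. For $m=O(n)$, Grishin and Zabokritskiy \cite{GZ26} obtained $O(n\sqrt{\log n}(\log\log n)^{1/4})$, and Cai \cite{Cai26} obtained nearly the same bound.

These gains shrink as the average degree grows, and they vanish at $m=n\sqrt{\log n}$. Yet the sorting term $n\log n$ dominates Dijkstra's running time up to $m=n\log n$. It is natural to ask how far this term can be lowered while the cost per edge stays nearly constant.

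\subsection{Our results}

\begin{theorem}\label{thm:main}
There is a randomized comparison-addition algorithm for single-source shortest paths on directed graphs with non-negative real weights that is always correct and runs in expected time
\[O\big((m+n\log^{2/3}n)\log\log n\big).\]
\end{theorem}

Nothing is assumed about the ratios between weights. The bound is asymptotically smaller than all the bounds above whenever $m/n$ is both $\omega(\log^{1/6}n\log\log n)$ and $o(\log n/\log\log n)$. For $n\sqrt{\log n}\le m\le n\log^{2/3}n$ it replaces $O(n\log n)$ by $O(n\log^{2/3}n\log\log n)$.

The theorem does not improve the known bounds for $m=O(n)$. We also do not reach $O(m+n\sqrt{\log n})$, which would extend the sparse exponent to every density. We do not know how to remove the randomization.

\paragraph{Technical Overview.}
As in \cite{DMMSY25}, the algorithm recursively divides the range of distances. As in \cite{DLWX18,DMSY26}, it groups vertices along small trees, and a group passes through the recursion as one queue item. The earlier algorithms pay for edges in two ways. They rescan edges whenever they rebuild the trees, and they pay for each tree edge whose ends fall into different subproblems. Let $t\approx\log^{1/3}n$. We use three ideas.
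\begin{itemize}
\item \emph{Short edge lists.} Sample roughly one vertex in $t$ as a \emph{marker}. A vertex $v$ first shares a queue item with all vertices whose lightest edge to an unsettled marker leads to the same marker as its own. If that marker belongs to the current subproblem, it pays for the item. If it does not, then only about $t$ edges of $v$ can still matter. We cannot tell the two cases apart, so occasionally we extract those edges at a random moment.
\item \emph{Two kinds of separation.} Every vertex links to its best out-neighbor with respect to a potential. The two ends of a link separate for one of two reasons. The head may be settled first. This can happen once per edge, but it is visible and cheap to repair. Or the link may reach beyond the subproblem. This is invisible, but then all edges of the tail do so, and raising its potential removes the tail from the deeper recursion. We therefore rebuild the trees every $t$ levels from cached information, and raise potentials and rescan edges only every $t^2$ levels.
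\item \emph{Canonical contraction.} Links may form cycles. We contract them, and one vertex of each contracted set finds an exit by a private Dijkstra search. A rebuild repeats the earlier contractions unless one of their vertices has been settled, so these searches can be reused.
\end{itemize}

\subsection{Related Works}

A publicly posted, unrefereed algorithm known as C-HD (see the discussion in \cite{GZ26}) also targets intermediate densities. Its announced leading term is $m^{1/3}(n\log n)^{2/3}$, for $m$ up to about $n\log^{3/4}n$. We have not checked this bound and do not use it. It exceeds ours throughout the range stated above.

For undirected graphs, the sorting barrier was broken in \cite{DMSY23} by sampling vertices; see also \cite{KR26}. Gholami and Hajiaghayi \cite{GH26} recently gave an $O(m+n\log\log\log n)$ expected bound for that case. For directed graphs with integer weights on the word RAM, $O(m+n\log\log n)$ time is possible \cite{Tho04}.

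Several of our ingredients are borrowed. The bounded recursion, its partial executions and its block queue come from \cite{DMMSY25}. Searches that stop on meeting an earlier tree, and the charging of groups to cut tree edges, come from \cite{DLWX18,DMSY26}. Following best edges along a path and contracting cycles is the method of \cite{Edm67,GGST86} for optimum branchings. Potentials are used as in A$^*$ search \cite{HNR68}, and raising them after a local search is familiar from auction algorithms \cite{Ber91} and adaptive A$^*$ \cite{KL05}.

\section{Preliminaries}

We write $w_{uv}$ for the weight of $(u,v)$ and $d(v)$ for the distance from $s$ to $v$. We assume that all vertices are reachable and that $n$ exceeds a suitable constant. We also assume $m<n\log n$, since otherwise \cite{FT87} takes $O(m)$ time.

\paragraph{Degrees and Parameters.}
Delete loops and all but the lightest of parallel edges. Replace each vertex by a zero-weight directed cycle of copies, each taking at most $\lceil m/n\rceil$ of its edges. This preserves distances and changes $n$ and $m$ by constant factors. For the new graph put
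\[L=\lceil\log n\rceil,\quad \lambda=\lceil\log L\rceil,\quad t=\lceil L^{1/3}\rceil,\quad k=\lfloor t/(4\lambda)\rfloor,\quad F=L^4 .\]
Let $\Lambda$ be the least multiple of $t^2$ with $F^\Lambda>n$. Then $\Lambda\le L$ and $\Lambda=O(L/\lambda)=O(kt^2)$. All in- and out-degrees are $O(m/n)$ and less than $2L$. Our goal is expected time $O((m+nt^2)\lambda)$.

\paragraph{Comparison-Addition Model.}
Adding or comparing two reals takes unit time, as do the usual operations on $O(\log n)$-bit indices and drawing a random index. We store a difference $a-b$ as the pair $(a,b)$, so subtraction is available at constant cost.

\paragraph{Breaking Ties.}
Number the vertices $0,\dots,n-1$ with $s=0$. Replace $w_{uv}$ by the pair $(w_{uv},\,n+v-u)$, with coordinatewise addition and lexicographic order. All weights are now positive, and the first coordinates of the distances are the original distances. The second coordinate of the length of any $s$--$v$ walk is $v$ modulo $n$. Thus walks from $s$ to different vertices have different lengths.

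\paragraph{Markers.}
Let $\Omega$ be $(0,1)$ plus the sum of all weights. Give each vertex a private new \emph{sink}, joined to it by an outgoing edge of weight $\Omega$. Sinks are not counted in $n$. They are exactly the vertices at distance at least $\Omega$.

Sample each non-sink vertex independently with probability $1/k$, and let $M$ be the sample. The \emph{markers} are the sinks and the vertices of $M$. For each non-sink $v$, sort its edges to markers by weight. Let $\capof(v)$ be the first head in this order that is not yet settled. We say that $v$ makes a \emph{step} each time its cap moves past one edge. The expected total number of steps is at most $m/k$.

\paragraph{Labels Used in the Algorithm.}
The label $\lab v$ is $\infty$ or the length of an $s$--$v$ walk. Initially only $\lab s=0$ is finite. A vertex is \emph{complete} if $\lab v=d(v)$. To \emph{settle} $v$ is to mark it as settled and relax all its outgoing edges. Each vertex is settled at most once.

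\section{The Main Result}

\subsection{The Algorithm}

The algorithm is a recursive bounded multi-source procedure \textsc{BMSSP}. A call $C$ has a level in $[0,\Lambda]$, a bound $B_C$, and a non-negative \emph{potential} $\pi_C$ on the vertices. The potential is zero on markers and is fixed while $C$ runs. If $A$ is the parent of $C$, then $B_C\le B_A$ and $\pi_C\ge\pi_A$. Define
\[\alpha_C(v)=B_C-\pi_C(v),\qquad \gamma_C(v)=\min\{B_C,\alpha_A(v)\},\]
so that $\alpha_C\le\gamma_C\le\alpha_A$. The top call has level $\Lambda$, potential $0$, and $B_C=\gamma_C=\Omega$.

An unsettled vertex $v$ is \emph{held} by the deepest running call $C$ with $\lab v<\gamma_C(v)$, if there is one. It is in the \emph{queue} of $C$ if $\lab v<\alpha_C(v)$, and in the \emph{deferred set} of $C$ otherwise. Deferred vertices wait until the end of the call.

There is a global clock $\tau$, initially $0$. Let $b_C$ and $e_C$ be its values when $C$ starts and ends. A vertex $v$ is \emph{live at} $C$ if it is unsettled and $\gamma_C(v)>b_C$.

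\begin{lemma}[Bounded Multi-Source Shortest Path]\label{lem:bmssp}
In Algorithm~\ref{alg:main} the clock never decreases, and every call $C$ has $b_C<B_C$ and $e_C\le B_C$. When $C$ starts and when it ends:
\begin{enumerate}
\item every settled vertex is complete and has distance less than $\tau$;
\item every $v$ with $d(v)<\min\{\tau,\gamma_C(v)\}$ is settled.
\end{enumerate}
The top call ends with $\tau=\Omega$.
\end{lemma}

Theorem~\ref{thm:main} follows from this lemma and the time bound of Lemma~\ref{lem:time}. We now describe the parts of the algorithm.

\paragraph{Packets and Queues.}
The vertices of a queue are divided into \emph{packets} of at most $L^2$ vertices. A packet is a balanced search tree ordered by label, and its \emph{value} is its least label. Inserting a vertex, deleting one, or splitting at a bound takes $O(\lambda)$ time. Some packets have \emph{names}, defined below.

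When a label decreases, we remove the vertex from its old place and update the value of its old packet. We find the call that now holds it by binary search on the stack. There it enters the deferred set, or enters the queue as an unnamed singleton packet.

\begin{lemma}[cf.\ {\cite[Lemma 3.3]{DMMSY25}}]\label{lem:queue}
Given $P\ge1$, a queue that receives $N$ insertions in all can support insertion and deletion in amortized time $O(\log(2+N/P))$. It can also \emph{pull} its $P$ smallest items (all items, if there are fewer) and report the least remaining value, within the same time per pulled item.
\end{lemma}
\begin{proof}
Divide the value range into intervals, kept in a balanced search tree. Each interval has an unordered list of at most $P$ items. An overfull list is split at its median in $O(P)$ time, so $O(1+N/P)$ lists are ever created. To pull, collect lists from the front until more than $P$ items or all items have been seen, and use linear-time selection. Empty lists met on the way are merged into their successors.
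\end{proof}

A call at level $l\ge1$ uses this structure with $P=F^{l-1}$. New packets wait in an unordered buffer, which counts as part of the queue and is emptied into the structure just before a pull. A call at level $0$ uses a binary heap of single vertices, with the same kind of buffer.

\paragraph{Epochs and Lists.}
A call whose level is a positive multiple of $t$ is the \emph{first call} of a \emph{short epoch}. This epoch consists of the call and its descendants on the next $t-1$ levels. \emph{Long epochs} are defined in the same way with $t^2$ in place of $t$. All calls of a long epoch have the same potential. A call at level $0$ has the potential of its parent.

A call $C$ may try to \emph{take a list} of a vertex $v$. It collects those edges of $v$ that are no heavier than the edge to $\capof(v)$ and whose heads are live at $C$. If there are at most $t$ of them, it keeps them until it ends. The current $\capof(v)$ is the \emph{marker of the list}. An attempt costs $O(m/n)$ time.

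Now fix a long epoch $\LE$ with potential $\pi$. A vertex is \emph{present} if it is live at the first call of $\LE$. The \emph{list of $v$ in $\LE$} is the latest list of $v$ kept by a proper ancestor of that first call. A non-marker is \emph{open} if it has such a list and the marker of the list is unsettled. Other non-markers are \emph{hidden}.

\paragraph{Local Searches.}
Within $\LE$, each vertex $r$ has a private Dijkstra search, which advances only on request. It consists of a sequence of \emph{scanned} vertices $p$ with path lengths $\delta_r(p)$, a heap of \emph{candidates}, and a \emph{radius} $\rho_r$.

The first scan is of $r$ itself, and sets $\delta_r(r)=0$ and $\rho_r=\pi(r)$. Scanning $p$ makes each edge $(p,y)$ of its list with $y$ present a candidate, with key $\delta_r(p)+w_{py}+\pi(y)$. A candidate is \emph{usable} if $p$ and $y$ are unsettled and $r$ has not scanned $y$. The \emph{best} candidate is the usable one of least key, with ties broken by vertex numbers. Each later scan is of the head $y$ of the best candidate $(p,y)$, and sets $\delta_r(y)=\delta_r(p)+w_{py}$.

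A \emph{cluster} is a set $Q$ of unsettled vertices with a \emph{leader} $r\in Q$. Its \emph{target} is defined as follows.
\begin{itemize}
\item If $r$ has scanned an unsettled vertex outside $Q$, the target is the first such vertex.
\item Otherwise, if $r$ has a best candidate and its head is outside $Q$, the target is this head.
\item Otherwise $Q$ has no target.
\end{itemize}
Whenever the algorithm consults the best candidate, it sets $\rho_r$ to its key. Suppose that disjoint clusters form a cycle, each having its target in the next. To \emph{merge} them is to replace them by their union. The new leader is the leader of the largest one, with ties broken by the leaders' numbers.

The searches define a raised potential on unsettled vertices:
\begin{equation}\label{eq:raise}
\pi^+(v)=\max\big(\{\pi(v)\}\cup\{\rho_r-\delta_r(v): r\text{ has scanned }v\}\big).
\end{equation}
A long epoch directly below $\LE$ takes as its potential the function $\pi^+$ at the time it starts. No search of $\LE$ advances while that epoch runs.

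\paragraph{Walks.}
Each short epoch builds its own forest of in-trees, initially empty. Its edges are called \emph{links}, and need not be edges of $G$. The forest grows by the walks of Algorithm~\ref{alg:walk}. A walk adds at most $k$ vertices and makes at most one scan. Its clusters have fewer than $k$ vertices, all open.

\begin{algorithm}[ht]
\caption{Extending the Forest}\label{alg:walk}
\begin{algorithmic}[1]
\Function{Walk}{$x$}
\State $y\gets x$; start an empty stack of clusters
\Loop
  \If{$y$ is in the forest} \textbf{stop} with end vertex $y$ \label{ln:old}\EndIf
  \State add $y$ to the forest
  \If{$y$ is not open or is the $k$-th vertex added} \textbf{stop} with end vertex $y$ \label{ln:new}\EndIf
  \State push the cluster $\{y\}$
  \Repeat
    \State let $Q$ be the top cluster and $r$ its leader
    \If{$Q$ has no target}
      \State let $r$ make one scan; erase any link of $r$; \textbf{stop} with end vertex $r$
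    \EndIf
    \State $y\gets$ the target of $Q$; set the link of $r$ to $y$
    \If{$y$ is in a cluster on the stack} merge that cluster with all clusters above it\EndIf
  \Until{$y$ is in no cluster on the stack}
\EndLoop
\EndFunction
\end{algorithmic}
\end{algorithm}

By induction on the merges, the links of the non-leaders of a cluster stay inside it and lead to its leader. Hence the links of a walk form a tree directed toward its end vertex.

\paragraph{Groups and Names.}
The forest is covered by link-disjoint subtrees called \emph{groups}. The \emph{top} of a group is the vertex toward which its links lead. A vertex belongs to the group containing its link. A vertex without a link belongs to one designated group of which it is the top.

A walk that stops on line~\ref{ln:old} is added to the group of its end vertex. Any other walk forms a new group. If it stops on line~\ref{ln:new} at a hidden vertex, that vertex is the \emph{anchor} of the group.

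When a group exceeds $3k$ links, it has at most $4k$. We then split it at a centroid into two subtrees that share one vertex and each have at least a third of the links. This takes $O(k)$ time. The two parts are new groups without anchors.

The \emph{name} of a group with anchor $v$ is $\capof(v)$, as long as $v$ has made fewer than $\lambda$ steps since the group was created. In all other cases the name is the group itself, and we call it \emph{private}. A marker name becomes \emph{obsolete} when the marker is settled, and a private name when the group is split. A vertex that is packed under a marker name remembers its anchored group, even if that group is later split.

\paragraph{Opening a Call.}
The input of a call $C$ is a set of packets. The call begins with the following steps. At level $0$ it performs only the first two.
\begin{enumerate}
\item Unpack the unnamed packets. If $C$ is at level $0$ or begins a short epoch, unpack all packets.
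\item Move every input vertex with $\lab v\ge\alpha_C(v)$ to the deferred set.
\item For each remaining unpacked vertex $x$ in turn, run $\textsc{Walk}(x)$ if $x$ is not in the forest.
\item Unpack the packets whose names are obsolete.
\item Put each unpacked vertex in the packet bearing the name of its group, creating it if necessary.
\item For each packet with a marker name, toss a fresh coin that succeeds with probability $1/(2t^2)$. On success, try to take a list of the \emph{packet's anchor}, meaning the anchor of the group remembered by its least vertex.
\end{enumerate}
The resulting packets form the queue. Named packets arise only in this way, so the names in a queue are distinct. A named packet has at most $2L(3k+1)\le L^2$ vertices. It is used under one potential $\pi$ only, and stores subtree maxima of $\lab v+\pi(v)$. Thus step~2 costs $O(\lambda)$ per packet and per vertex moved or unpacked.

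\paragraph{Ending a Call.}
A call $C$ ends by settling its deferred vertices in a \emph{flush}. Let $\LE_0,\dots,\LE_j$ be the running long epochs, with potentials $0=\pi_0\le\dots\le\pi_j=\pi_C$. An unsettled vertex $v$ is \emph{due} if $\lab v<\min\{\tau,\gamma_C(v)\}$. The \emph{rank} of a value $h$ at $v$ is the least $i$ with $h+\pi_i(v)\ge B_C$. We will see that due labels have rank in $[1,j]$.

The flush runs stages $i=j,\dots,1$, skipping empty ones. In stage $i$, consider each vertex $u$ that is due with a label of rank $i$ when the stage begins. Run a separate Dijkstra search from $u$, starting at value $\lab u$ and using the lists of $\LE_{i-1}$. The search accepts a value $h$ at an unsettled vertex $v$ only if
\begin{equation}\label{eq:flush}
h<\min\{\tau,\ \gamma_C(v),\ B_C-\pi_{i-1}(v)\}.
\end{equation}
It lowers labels to the values it finds. After these searches, settle all due vertices whose labels have rank $i$.

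Finally, $C$ \emph{hands over} the vertices it still holds to the queue of its parent. They travel in unnamed packets called \emph{bundles}. Existing bundles are passed intact. All other vertices are put in new bundles of size $L^2$, except that one may be smaller.

\begin{algorithm}[ht]
\caption{Bounded Multi-Source Shortest Path}\label{alg:main}
\begin{algorithmic}[1]
\Function{BMSSP}{$l,B,\mathcal P$} \Comment{top call: $l=\Lambda$, $B=\Omega$, $\mathcal P=\{\{s\}\}$}
\State begin a short or long epoch if $l$ requires it; open the call with input $\mathcal P$
\While{the queue is non-empty and fewer than $F^{l+1}$ vertices were settled during this call}
  \If{$l=0$}
    \State remove the vertex of least label from the queue and settle it
  \Else
    \State pull $F^{l-1}$ packets; $B'\gets$ the least remaining value, or $B$ if none remains
    \State split the pulled packets at $B'$; put back the parts with labels $\ge B'$
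    \State \Call{BMSSP}{$l-1$, $B'$, the parts with labels $<B'$} \Comment{both parts keep the name}
  \EndIf
\EndWhile
\If{the queue is empty}
  \State $\tau\gets B$
\ElsIf{$l=0$}
  \State $\tau\gets$ the least label in the queue
\EndIf
\State flush; discard the lists taken by this call; hand over
\EndFunction
\end{algorithmic}
\end{algorithm}

A call is \emph{full} if its loop ends with an empty queue, and \emph{partial} otherwise.

\subsection{Observations and Discussions on the Algorithm}

This subsection is informal. A packet costs $O(\lambda)$ on each level, so we can afford $O(m+nt^2)$ pairs of a packet and a call.

\paragraph{Who pays for a packet?}
Start at a vertex of the packet and follow links until the top of its group is reached or the next vertex lies outside the subproblem.
\begin{itemize}
\item We may reach a marker or the top of a large group. There are about $n/k$ of these per level, and $\Lambda n/k=O(nt^2)$.
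\item We may reach an anchor. If its cap is in the subproblem, the cap pays. Otherwise the anchor gets a list after about $t^2$ coin tosses, and soon becomes open for good.
\item We may meet a link to a settled vertex. This lasts at most $t$ levels. It happens about once per listed edge, and there are $O(nt)$ such edges.
\item We may meet a link that reaches beyond the subproblem. This lasts at most $t^2$ levels and happens once per vertex, because the next long epoch defers the tail.
\item We may reach a vertex where a walk stopped to make a scan. This lasts at most $t$ levels, and there are $O(nt)$ scans.
\end{itemize}

\paragraph{Why stop after one scan?}
A walk that has left the subproblem cannot detect this. The limit keeps the cost of such a walk at $O(t\lambda)$.

\paragraph{Why is deferring safe?}
The potential of a vertex is at most its distance to any live marker. More generally, labels that pass through a deferred vertex can only produce labels that are deferred as well or lie beyond the bound. So the children of a call never need them.

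\subsection{Correctness Analysis}

We argue by induction on the execution. Thus we assume that so far the clock has not decreased and that $b_C<B_C$ for every call. It follows that a vertex live at a call is live at all its ancestors, and that unsettled markers are always live.

The potential $\pi$ of a long epoch is \emph{feasible} if $\pi(v)\le w_{vy}+\pi(y)$ for every edge of $G$ between present vertices.

\begin{lemma}[Local Searches]\label{lem:search}
The potential $\pi$ of every long epoch is feasible, and its searches have the following properties.
\begin{enumerate}
\item[(a)] The radius $\rho_r$ never decreases. If $r$ has scanned $y$ or returned $y$ as a target, then $d(y)+\pi(y)\le d(r)+\rho_r$. Fewer than $k$ of the vertices scanned by $r$ are unsettled.
\item[(b)] Let $(v,y)$ be an edge between present vertices, where $r$ has scanned $v$ and $\delta_r(v)+w_{vy}+\pi(y)<\rho_r$. Then the edge is in the list of $v$, $r$ has scanned $y$, and $\delta_r(y)\le\delta_r(v)+w_{vy}$.
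\end{enumerate}
\end{lemma}
\begin{proof}
The zero potential is feasible. We assume that $\pi$ is feasible, prove (a) and (b), and deduce that $\pi^+$ is feasible. Note that whenever the best candidate of $r$ is consulted, all unsettled vertices scanned by $r$ lie in its cluster and are therefore open. In particular the edge from $r$ to the marker of its list is usable, so a best candidate exists.

(a) A scan of $p$ occurs at radius $\delta_r(p)+\pi(p)$. By feasibility it creates only keys at least this large. So the least usable key never decreases. Each key is the length of an $r$--$y$ path plus $\pi(y)$, which gives the inequality. The last claim holds because clusters have fewer than $k$ vertices.

(b) Let $\kappa=\delta_r(v)+w_{vy}+\pi(y)$. When $v$ is scanned, $\rho_r\le\kappa$. Consider the first time the radius exceeds $\kappa$. Then $v$ is open, so its edge to the marker $z$ of its list is usable. Hence $\delta_r(v)+w_{vz}>\kappa$, and so $w_{vy}<w_{vz}$. Since $y$ is present, it was live when the list was taken. Thus $(v,y)$ is in the list and is a candidate with key $\kappa$. It cannot be usable, so $y$ has been scanned. That scan occurred at radius at most $\kappa$, which gives $\delta_r(y)+\pi(y)\le\kappa$.

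Finally let $(v,y)$ join present vertices, and let $r$ have scanned $v$. If $\kappa\ge\rho_r$, then $\rho_r-\delta_r(v)\le w_{vy}+\pi(y)$. Otherwise (b) gives $\rho_r-\delta_r(v)\le w_{vy}+\rho_r-\delta_r(y)$. By \eqref{eq:raise}, $\pi^+(v)\le w_{vy}+\pi^+(y)$. Markers are never scanned, so their potential stays zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bmssp}]
Properties 1 and 2 hold when the top call starts. Assume they held at the start of $C$ and of its ancestors. Let $R_C$ be the current set of unsettled $v$ with $d(v)<\gamma_C(v)$. By property~2 such a vertex has $d(v)\ge b_C$, so it is live at $C$ and at all ancestors. We first claim:
\begin{quote}
$(*)$ If $v\in R_C$, $u$ is unsettled and $d(u)+w_{uv}=d(v)$, then $u\in R_C$. Moreover $d(u)+\pi_A(u)\le d(v)+\pi_A(v)$ for $A=C$ and for every ancestor $A$.
\end{quote}
The second part follows from the first by feasibility. The first is clear for the top call. For another call with parent $A$ we have $v\in R_A$. So $(*)$ for $A$ gives $d(u)+\pi_A(u)\le d(v)+\pi_A(v)<B_A$. Also $d(u)<d(v)<B_C$. Hence $u\in R_C$.

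On a shortest path to an unsettled $v$, call the vertex after the last settled one the \emph{entry} of $v$; if none is settled, the entry is $s$. The entry is complete. Suppose $C$ is the deepest running call and $d(v)<\alpha_C(v)$. Then $(*)$ shows that the entry of $v$ is in the queue of $C$.

\emph{The loop.} We show that just before the flush, property~1 holds and
\begin{equation}\label{eq:loop}
\text{every $v$ with $d(v)<\min\{\tau,\alpha_C(v)\}$ is settled.}
\end{equation}
This is true at the start. While it is true, all labels in the queue lie in $[\tau,B_C)$.

At level $0$, the vertex of least label is complete, because its entry is also in the queue. The settled labels increase, and are smaller than all labels left in the queue. If the queue is non-empty at the end, the entry argument gives \eqref{eq:loop} for the new clock value.

At a higher level, let $D$ be the next child. Its input is exactly the set of unsettled vertices with $\lab v<\gamma_D(v)$, and $B_D>\tau$. As $\gamma_D\le\alpha_C$, statement \eqref{eq:loop} gives property~2 at the start of $D$. When $D$ ends we have $\tau\le B_D$, so $\min\{\tau,\gamma_D\}=\min\{\tau,\alpha_C\}$ and \eqref{eq:loop} holds again. A full child settles its whole input and a partial child exhausts its budget, so the loop terminates.

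At any level, if the queue becomes empty, then no unsettled vertex has $d(v)<\alpha_C(v)$. So \eqref{eq:loop} holds with $\tau=B_C$.

\emph{The flush.} Let $U=\{v\in R_C:d(v)<\tau\}$, and call the rank of $d(v)$ the \emph{true rank} of $v$. By \eqref{eq:loop}, true ranks in $U$ lie in $[1,j]$. A due vertex is in $U$, and the rank of its label is between $1$ and its true rank.

Suppose all vertices of $U$ with true rank above $i$ have been settled when stage $i$ begins. Then a due vertex with a label of rank $i$ has true rank $i$. Let $u$ be such a vertex. As $\pi_i(u)>\pi_{i-1}(u)$, we have $\pi_i(u)=\rho_r-\delta_r(u)$ for a search $r$ of $\LE_{i-1}$.

Take any path in $G$ from $u$ through unsettled vertices whose values all satisfy \eqref{eq:flush}. Its vertices are in $R_C$, hence present in $\LE_{i-1}$. A prefix of length $\ell$ ending at $y$ satisfies
\[\delta_r(u)+\ell+\pi_{i-1}(y)<\delta_r(u)+B_C-\lab u\le\rho_r.\]
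Apply Lemma~\ref{lem:search}(b) along the path. It shows that the path uses only list edges and vertices scanned by $r$, with $\delta_r(y)\le\delta_r(u)+\ell$. So the flush search from $u$ covers all such paths, and it visits fewer than $k$ vertices.

Now let $v\in U$ have true rank $i$. By $(*)$, all vertices of its shortest path from its entry onward are in $U$ and have true rank at least $i$, hence exactly $i$. The entry is complete, so the search from it makes $v$ complete. Thus stage $i$ settles exactly the vertices of true rank $i$, all complete. Properties 1 and 2 therefore hold when $C$ ends.

The top call cannot settle $F^{\Lambda+1}>n$ vertices, so it is full.
\end{proof}

\subsection{Time Complexity Analysis}

Say that $v$ is \emph{core} in a call $C$ if
\[b_C\le d(v)\quad\text{and}\quad d(v)+\pi_C(v)<e_C.\]
We use the following consequences of Lemma~\ref{lem:bmssp}.
\begin{itemize}
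\item A vertex is core in $C$ if and only if it is unsettled when $C$ starts and $d(v)+\pi_C(v)<e_C$. It is then settled during $C$.
\item In a full call, every input vertex that is not deferred in step~2 is core.
\item A vertex that is core in a call is core in its parent. Calls that are not nested have disjoint intervals $[b_C,e_C)$. So the calls in which $v$ is core form a downward path from the top call.
\end{itemize}
Say that $v$ is \emph{final} in a long epoch if it is core in the first call of that epoch, but not in the first call of any deeper long epoch. Each vertex is final in at most one long epoch.

\begin{lemma}\label{lem:core}
Let $C$ be a call of a long epoch $\LE$, and let $u$ be core in $C$ and not final in $\LE$. Suppose that by the end of the opening of $C$, the search of $u$ in $\LE$ has scanned $y$ or returned $y$ as a target. If $y$ is unsettled when $C$ starts, then $y$ is core in $C$.
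\end{lemma}
\begin{proof}
Let $\rho$ be the radius of $u$ at the end of the opening. The vertex $u$ is core in the first call $D$ of a deeper long epoch, and $D$ is a descendant of $C$. By \eqref{eq:raise}, $\pi_D(u)\ge\rho$. By Lemma~\ref{lem:search}(a), $d(y)+\pi_C(y)\le d(u)+\rho<e_D\le e_C$.
\end{proof}

\begin{lemma}\label{lem:partial}
The inputs of all partial calls contain at most $n$ vertices in total, and there are at most $2n/F$ partial calls.
\end{lemma}
\begin{proof}
A partial call at level $l$ settles at least $F^{l+1}$ vertices, so there are at most $n/F^{l+1}$ of them. Each receives at most $L^2F^l$ vertices. Sum over the $\Lambda+1\le L^2$ levels.
\end{proof}

Next we show that contraction is canonical. At a given moment in a long epoch, call a cluster \emph{valid} if it can be built from singletons of unsettled vertices by merging cycles under the current targets.

\begin{lemma}\label{lem:canon}
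A cluster built by a walk stays valid as long as none of its vertices is settled. At any moment, the valid clusters containing a given vertex are nested. If two of them have different leaders, one is at least twice as large as the other.
\end{lemma}
\begin{proof}
For the first claim it suffices to show that the target $y$ of a cluster $Q$ stays the same while $Q\cup\{y\}$ is unsettled. This is clear if the leader has scanned $y$. Otherwise all unsettled scanned vertices lie in $Q$, and the best candidate is $(p,y)$ with $p\in Q$. Until the next scan, the set of usable candidates only shrinks and still contains $(p,y)$. So $(p,y)$ stays best, and the next scan, if there is one, is of $y$.

For the other claims, start from the partition into singletons and merge cycles until none remains. Each cluster has at most one target, which does not depend on the other clusters. So two different cycles are disjoint, merging one leaves the other available, and the two merges commute. By induction on the number of clusters, all maximal sequences of merges perform the same set of merges. Every valid cluster occurs in one such sequence, and hence in all of them. In a single sequence the clusters containing a vertex are nested, and their leader changes only in a merge with a cluster at least as large.
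\end{proof}

A walk in a call $C$ of $\LE$ is \emph{good} if $C$ is full and the walk adds no vertex that is both core in $C$ and final in $\LE$. Otherwise it is \emph{bad}. A good walk starts at a core vertex, and each later vertex is a target returned by an earlier one. By Lemma~\ref{lem:core}, all its vertices are core in $C$.

\begin{lemma}[Walks and Scans]\label{lem:scans}
There are $O(nt)$ bad walks. All walks together add $O(ntk)$ vertices to forests and make $O(nt)$ scans.
\end{lemma}
\begin{proof}
Partial calls make at most $n$ walks. A vertex is added at most once per short epoch. It is core in calls of at most $t$ short epochs of the long epoch in which it is final. So there are at most $n+nt$ bad walks, and each adds at most $k$ vertices and makes at most one scan. Good walks add each vertex at most $\Lambda/t=O(tk)$ times.

It remains to count scans by good walks. Fix $\LE$ and a vertex $v$, and list these scans of $v$ in order of time. Each is made by a different leader, for a cluster that contains $v$. Cut the list greedily into \emph{runs}: a new run begins when a cluster of the current run has a settled vertex. At the last scan of a run all its clusters are valid. By Lemma~\ref{lem:canon}, the run has at most $1+\log k$ scans.

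Consider a run that is not the last, and let $Q$ be its largest cluster. Let $Z$ be the last call of $\LE$ at whose opening all of $Q$ is unsettled. Consider the period from that opening to the next opening in $\LE$. In this period some vertex of $Q$ is settled, but $v$ is not. The call $Z$ has no child in $\LE$, since such a child would be opened before anything is settled. So $Z$ ends within the period, and $v$ is not core in $Z$. We claim that some $y\in Q$ that is settled in the period is final in $\LE$.
\begin{itemize}
\item Suppose $Q$ has vertices that are core in $Z$. They are all settled in the period. If none of them is final, consider the merges that built $Q$. In each, a part consisting of core vertices has a core target by Lemma~\ref{lem:core}. By induction on the merges, a cluster that has one core vertex then consists of core vertices. This contradicts $v\in Q$.
\item Otherwise take any $y\in Q$ settled in the period. It is core in the first call of $\LE$, because the walk that built $Q$ was good. If it were not final, it would be core in a call $Z'$ on the lowest level of $\LE$, and would be settled during $Z'$. That forces $Z'=Z$, a contradiction.
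\end{itemize}
Charge the run to $y$. The vertex $y$ determines $\LE$ and $Z$. All clusters $Q$ charged to $y$ contain $y$ and are valid at the end of the opening of $Z$. So they are nested and cover fewer than $k$ vertices $v$. Each $v$ charges $y$ at most once, since its later runs begin after $y$ is settled.

Thus there are at most $nk$ runs that are not last, and at most $n\Lambda/t^2=O(nk)$ last runs. They contain $O(nk\lambda)=O(nt)$ scans.
\end{proof}

Let $C$ be a call of a short epoch $\SE$. A vertex $u$ \emph{breaks} in $C$ if it is core in $C$ and, after the opening of $C$, has a link in $\SE$ to a vertex that is not core in $C$. Let $\beta$ be the number of pairs $(u,\SE)$ such that $u$ breaks in some call of $\SE$. Each pair accounts for at most $t$ calls. Let $X$ be the total length of all lists ever taken.

\begin{lemma}\label{lem:breaks}
$\beta\le X+O(nt)$.
\end{lemma}
\begin{proof}
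At most $nt$ pairs have $u$ final in the long epoch containing $\SE$. For any other pair, let $u$ break in $C$ and let its link lead to $y$. By Lemma~\ref{lem:core}, $y$ was settled after the link was set and before $C$ started.

Suppose some vertex that was unsettled and already scanned by $u$ when the link was set is settled before $C$ starts. Charge the pair to that scan. Deeper short epochs in which $u$ is core begin after $C$ starts. So each scan is charged at most once.

Otherwise $y$ was the head of the best candidate $(p,y)$ of $u$. The vertex $p$ was in the cluster of $u$ and is still unsettled when $C$ starts. By Lemma~\ref{lem:core}, $p$ is core in $C$. Charge the pair to the list edge $(p,y)$. Deeper short epochs in which $p$ is core begin after $y$ is settled, so only one short epoch charges this edge. In that epoch $p$ is added by a single walk. When a leader of a cluster containing $p$ loses its role in a merge, the vertex it links to joins the merged cluster. So no later leader of a cluster containing $p$ links to the same vertex, and the edge is charged only once.
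\end{proof}

We now count the packets that exist after the openings. Let $\Gamma$ be the number with marker names and $\Gamma'$ the number with private names, summed over all calls. Partial calls contribute at most $n$.

For a packet in a full call $C$, its least vertex $x$ is core. Let $g$ be the group that names the packet, or, for a marker name, the anchored group remembered by $x$. Follow the links of $g$ from $x$. Either we meet a vertex that breaks in $C$ and has its link in $g$, or the top of $g$ is core in $C$. In the second case call the packet \emph{rooted}.

Different private packets of $C$ have link-disjoint groups. The same holds for marker packets. Indeed, anchored groups are link-disjoint, and a marker name that is not obsolete must be the current cap of the anchor. Hence at most $t\beta$ packets of each kind in full calls are not rooted.

\begin{lemma}[Marker Packets]\label{lem:markers}
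$\Ex\Gamma=O(nt^2)$ and $\Ex\beta=O(nt)$. The expected number of attempts to take a list is $O(n)$.
\end{lemma}
\begin{proof}
For a non-sink $v$, order its out-neighbors by edge weight. Let $z^*(v)$ be the first marker in this order whose distance exceeds $d(v)$. It exists because of the sink. Let $Y(v)$ consist of the out-neighbors up to and including $z^*(v)$ whose distance exceeds that of every marker before $z^*(v)$. These objects depend only on the input and on $M$. Call $v$ \emph{lucky} if $|Y(v)|\le t$.

The number of vertices in $Y(v)$ that are farther than $v$ exceeds $i$ with probability at most $(1-1/k)^i$. Now condition on the sample among the vertices farther than $v$, which fixes $z^*(v)$. List the nearer out-neighbors before $z^*(v)$ by decreasing distance. Those in $Y(v)$ are the ones before the first marker, so their number obeys the same tail bound. Taking $i=\lfloor t/2\rfloor\ge2k\lambda$, we see that $v$ is unlucky with probability at most $2e^{-2\lambda}\le2/L^2$.

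Consider a rooted marker packet in $C$ with anchor $v$ and name $z=\capof(v)$. At most $\Lambda|M|$ such packets have $z$ core in $C$. For the others, $d(z)\ge e_C>d(v)$. All markers before $z$ are settled, and so have distance less than $b_C\le d(v)$. Thus $z=z^*(v)$. Unlucky vertices account for at most $\Lambda$ of these packets each, which is $O(n)$ in expectation.

Call a marker packet in any call $C$ \emph{eligible} if all of the following hold:
\begin{itemize}
\item its anchor $v$ is lucky and its name is $z^*(v)$;
\item $b_C\le d(v)<B_C$;
\item no proper ancestor of $C$ keeps a list of $v$ with marker $z^*(v)$.
\end{itemize}
Eligibility is determined before the packet's coin is tossed. Vertices live at $C$ have distance at least $b_C$, and settled markers have smaller distance. So on success the collected heads lie in $Y(v)$, and the list is taken. If $C$ is full, every later call $D$ with $b_D\le d(v)$ is a descendant of $C$, and $v$ has no further eligible packet. Hence at most $n$ eligible coins succeed in full calls. At most $n$ succeed in partial calls. The expected number of eligible packets is therefore at most $2n\cdot2t^2$.

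There remain the ineligible rooted packets with a lucky anchor $v$ and name $z^*(v)$. Among the calls in which $v$ is core, let $A$ be the highest that takes a list of $v$ with marker $z^*(v)$. All these packets lie in descendants of $A$. The marker $z^*(v)$ is unsettled at the start of every call in which $v$ is core, so later lists on this path of calls have the same marker. In a long epoch below that of $A$, the vertex $v$ is therefore open up to the opening of any such call, and cannot have become an anchor. So these packets lie in the long epoch of $A$, and there are at most $t^2$ for each $v$.

With Lemma~\ref{lem:breaks} and $\Lambda\,\Ex|M|=O(nt^2)$, we obtain
\[\Ex\Gamma\le t\,\Ex\beta+O(nt^2)\le t\,\Ex X+O(nt^2).\]
The expected number of successful coins is $\Ex\Gamma/(2t^2)$, and each adds at most $t$ to $X$. So $t\,\Ex X\le\Ex\Gamma/2$. For a fixed graph $\Gamma$ is bounded, so we may subtract, and all three claims follow.
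\end{proof}

\begin{lemma}[Private Packets and Renaming]\label{lem:private}
$\Ex\Gamma'=O(m+nt^2)$. The expected total number of vertices unpacked in step~4 is also $O(m+nt^2)$.
\end{lemma}
\begin{proof}
Say that a step of $v$ \emph{belongs to} a short epoch $\SE$ if it occurs after $\SE$ begins and before the start of a call of $\SE$ in which $v$ is core. Deeper short epochs in which $v$ is core begin after that call starts. So each step belongs to at most one short epoch. Charging $O(k)$ to every step costs $O(m)$ in expectation.

Every group produced by a split has at least $k$ links, so by Lemma~\ref{lem:scans} there are $O(nt)$ splits. Any other group without an anchor comes from a walk that made a scan, added $k$ vertices, or added a marker. There are $O(nt)$ walks of the first two kinds and $O(nt)$ bad walks. Good walks add at most $|M|\Lambda/t$ markers. So in expectation there are $O(nt)$ groups without anchors. The top of each is core in at most $t$ calls of its short epoch, which gives $O(nt^2)$ rooted packets.

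If a group with anchor $v$ has a rooted private packet, then $\lambda$ steps of $v$ belong to its short epoch. Charge its at most $t=O(k\lambda)$ rooted packets to these steps. Adding $n+t\beta$ for the other packets proves the first claim.

For step~4, partial calls contribute at most $n$. Each split causes $O(k)$ vertices to be unpacked. An anchored group has $O(k)$ vertices and at most $\lambda$ marker names, and each vertex is unpacked at most once for each name. At most $\beta$ anchored groups contain the link of a vertex that breaks, and they contribute $O(t\beta)$. For any other anchored group, suppose a vertex is unpacked from a packet named $z$ in a full call. That vertex is core, so the anchor $v$ is core too. The step of $v$ past $z$ then belongs to this short epoch. Charge it for the $O(k)$ vertices of the group that are unpacked from that name.
\end{proof}

\begin{lemma}[Time Complexity]\label{lem:time}
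The algorithm takes $O((m+nt^2)\lambda)$ expected time.
\end{lemma}
\begin{proof}
\emph{Set-up and lists.} Preprocessing and maintaining the caps take $O(m\lambda)$ time. By Lemma~\ref{lem:markers}, taking lists costs $O(n)\cdot O(m/n)$ in expectation. The lists of a vertex form a stack, in which binary search finds its list in any running long epoch. Each epoch depth has its own time-stamped vertex array. These arrays have total size $O(n\Lambda/t)=O(nt^2)$.

Each vertex stores its potentials in an array indexed by the $O(k)$ depths of long epochs. The array is filled up to the deepest running long epoch that raised the vertex, and its last entry applies to all greater depths. Extending it, and truncating it when that epoch ends, costs $O(k)$, which we charge to a scan of the vertex. So any $\pi_C(v)$ is available in $O(1)$ time. Finding the holder of a vertex or the rank of a label then takes $O(\lambda)$ time.

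\emph{Walks.} Suppose a walk adds $q$ vertices. Each is in clusters of at most $1+\log q$ different leaders. So the sizes of the leaders' largest clusters sum to $O(q\lambda)$, and relabeling the smaller parts in merges costs $O(q\lambda)$.

During the walk each leader keeps a cursor in its sequence of scanned vertices. The cursor passes over vertices of its cluster. It permanently deletes settled vertices together with their candidates. Unusable candidates are deleted when they reach the top of the heap. All settled vertices of the sequence are deleted before a scan, so a search never stores more than $k$ vertices and $kt$ candidates. Thus each scan pays $O(t\lambda)$ for creating and deleting its records.

At the end of the walk we update $\pi^+$ for each search whose radius changed. The unsettled vertices of such a search all lie in its leader's largest cluster, so this costs $O(q\lambda)$. By Lemma~\ref{lem:scans}, walks, scans and group splits take $O(nt^2\lambda)$ time in total.

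\emph{Settling.} The source of a flush search is settled in the same stage, so there are at most $n$ such searches. We showed that each visits fewer than $k$ vertices. So it costs $O(kt\lambda)$ and lowers fewer than $k$ labels. Settling relaxes each edge once. In all there are $O(m+nk)$ label decreases.

\emph{Queue operations.} Consider a call at level $l\ge1$, up to its last pull. Fewer than $F^{l+1}$ vertices have been settled, so there have been $O(LF^{l+1})$ label decreases. Hence the call and its descendants have held $O(LF^{l+1})$ distinct vertices. Each child settles at least as many vertices as it receives packets, so $O(F^{l+1})$ split packets have been put back. A full child hands over nothing, and at most $F$ children were partial. So $N=O(LF^{l+2})$ in Lemma~\ref{lem:queue}, and each operation costs $O(\lambda)$ per packet. The heap at level $0$ has size $O(LF)$, so the same bound holds there.

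\emph{Bundles.} A vertex put in a new bundle was in the input of that partial call, or was placed in it by a label decrease. So this happens $O(m+nk)$ times. By Lemma~\ref{lem:partial}, $O((m+nk)/L^2+n/F)$ bundles are created. A bundle only moves upward, because any part of it given to a child is unpacked. So each bundle is handed over at most $\Lambda\le L$ times.

\emph{Openings.} We count the vertices that are handled individually.
\begin{itemize}
\item A vertex unpacked from an unnamed packet got there by a label decrease or by bundling, or it is the initial source.
\item A vertex deferred in step~2 next has its label decreased, is settled, or is bundled.
\item Any other vertex unpacked in step~1 is in the input of a partial call, or is core in a call whose level is a multiple of $t$. This gives $O(n\Lambda/t)$ cases.
\item Step~4 is covered by Lemma~\ref{lem:private}.
\end{itemize}
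The total is $O(m+nt^2)$ in expectation. Each input packet either loses a vertex in one of these ways or is counted in $\Gamma+\Gamma'$. Each call has at least one input packet. Lemmas~\ref{lem:markers} and~\ref{lem:private} therefore bound the expected number of all remaining operations by $O(m+nt^2)$, and each costs $O(\lambda)$.
\end{proof}

Since $t^2=O(\log^{2/3}n)$ and $\lambda=O(\log\log n)$, this completes the proof of Theorem~\ref{thm:main}.

\end{document}
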